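# The sharp size of the singular set for doubly nonlinear parabolic systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $\partial_tD\psi(v)=\operatorname{div}DF(Dv)$ in $n$ space dimensions, where $\psi$ and $F$ are uniformly convex with bounded Hessians. For every finite-energy solution, the singular set has parabolic dimension less than $n$, each of its time slices has dimension less than $n-2$ when $n\ge3$, and it is empty when $n\le2$. The thresholds $n$ and $n-2$ are optimal when the number of components is unrestricted. To show this, we construct minimizers of smooth uniformly convex integrals whose singular sets have dimension arbitrarily close to $n-2$.

## 1. Introduction

Let $\Omega\subset\mathbb R^n\times\mathbb R$ be open. Let $\psi\in C^2(\mathbb R^m)$ and $F\in C^2(\mathbb R^{m\times n})$ satisfy
$$0<\theta\le D^2\psi\le\Theta,\qquad 0<\lambda\le D^2F\le\Lambda. \tag{1.1}$$
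A *weak solution* of
$$\partial_t\big(D\psi(v)\big)=\operatorname{div}DF(Dv) \tag{1.2}$$
is a distributional solution $v:\Omega\to\mathbb R^m$ with $v,Dv\in L^2_{\rm loc}$. Its singular set $\Sigma$ consists of the points with no neighbourhood on which $Dv$ is Hölder continuous. Put $\Sigma_t=\{x:(x,t)\in\Sigma\}$. We write $\mathcal P^s$ and $\dim_{\mathcal P}$ for Hausdorff measure and dimension in the metric $\max(|x-y|,|t-t'|^{1/2})$.

### Previous results

Hynd [H, Theorem 2] proved that $\mathcal P^{n+2-2\beta}(\Sigma)=0$ for some $\beta\in(0,1)$. For $n\ge3$ his proof gives any $\beta<1/(n+2)$. He assumes in addition that $v_t\in L^2_{\rm loc}$ and $v\in L^\infty_{\rm loc}H^1_{\rm loc}$. I know of no later improvement for general $\psi$ and $F$.

More is known for $\psi(v)=|v|^2/2$. Following Campanato [C], the bound $\dim_{\mathcal P}\Sigma\le n-\delta$ was obtained in [DM, DMS]. Nečas and Šverák [NS] proved everywhere regularity for $n\le2$.

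For stationary solutions, which are the minimizers of $\int F(Du)$, the classical bound on the dimension of the spatial singular set is $n-2-\delta$. The homogeneous examples of Šverák and Yan [SY1, SY2] and of Mooney and Savin [MS] give dimension $n-3$. This gap is recorded in the introduction of the recent paper [GT].

### New results

**Theorem A.** There is $\delta=\delta(n,m,\theta,\Theta,\lambda,\Lambda)\in(0,1)$ such that every weak solution of (1.2) has the following properties.

1. $v_t,D^2v\in L^{2+\delta}_{\rm loc}(\Omega)$.
2. On $\Omega\setminus\Sigma$, $Dv$ is locally Hölder continuous in the parabolic metric, with every exponent $\alpha<1$.
3. If $n\le2$, then $\Sigma=\emptyset$.
4. If $n\ge3$, then
$$\dim_{\mathcal P}\Sigma\le n-\delta,\qquad \dim_{\mathcal H}\Sigma_t\le n-2-\delta\quad\text{for every }t.$$

**Theorem B.** Let $n\ge3$ and $s<n-2$. There are an integer $m$, an integrand $F\in C^\infty(\mathbb R^{m\times n})$ with $0<\lambda\le D^2F\le\Lambda$, and a solution $u\in H^1(B_1;\mathbb R^m)$ of $\operatorname{div}DF(Du)=0$ with the following property. The map $u$ is smooth outside a relatively closed null set of Hausdorff dimension greater than $s$, and $Du$ is unbounded near every point of that set.

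The map $v(x,t)=u(x)$ solves (1.2) for every $\psi$. Hence, for $n\ge3$, taking suprema over all $m,\psi,F,v$ gives
$$\sup\dim_{\mathcal P}\Sigma=n,\qquad \sup\dim_{\mathcal H}\Sigma_t=n-2,$$
and neither supremum is attained. Theorem B also shows that the threshold $n-2$ of the classical elliptic theory is optimal. In our examples $m$ and $\Lambda/\lambda$ depend on $s$. We do not determine the best bound for fixed $m$.

### Borrowed ideas

Lemma 2.1 combines the energy inequality of Alt and Luckhaus [AL] with Landes' time mollification [L], which is used for doubly nonlinear problems in [BDMS]. Lemma 2.2 is the argument of [NS], and Lemma 3.2 is a variant of the blow-up argument in [H]. Prescribing $F$ and $DF$ on the range of $Du$ and then extending is the strategy of [SY1, SY2, MS]. Our reuse of finitely many coordinates at infinitely many scales is inspired by Assouad's embedding theorem [A].

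## 2. Second derivatives

For $z=(x,t)$ let $Q_r(z)=B_r(x)\times(t-r^2,t+r^2)$, and write $(f)_Q$ for the mean of $f$ over $Q$. Set
$$H_v=(|v_t|^2+|D^2v|^2)^{1/2},\qquad E_v(z,r)=r\,\big((H_v^2)_{Q_r(z)}\big)^{1/2}.$$
In Sections 2 and 3, constants depend only on $n,m,\theta,\Theta,\lambda,\Lambda$ unless otherwise indicated.

Let $W^{2,1}_q$ be the space of maps with $v,Dv,D^2v,v_t\in L^q$, and fix $q\in(2\frac{n+2}{n+4},2)$. By the parabolic embedding theorems [LSU, Ch. II], the map $v\mapsto(v,Dv)$ is compact from $W_q^{2,1}(Q_1)$ to $L^2(Q_1)$, and $W_2^{2,1}(Q_1)\subset L^\infty_tH^1_x$.

The maps with $H_v=0$ are the affine functions of $x$. So the usual compactness argument gives, for $Q=Q_r(z)$ and $\ell(y)=(v)_Q+(Dv)_Q(y-x)$,
$$\Big(\big(r^{-2}|v-\ell|^2+|Dv-(Dv)_Q|^2\big)_Q\Big)^{1/2}\le Cr\big((H_v^q)_Q\big)^{1/q}\le CE_v(z,r). \tag{2.1}$$

In this section $F$ need only be $C^{1,1}$, with (1.1) holding almost everywhere.

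**Lemma 2.1.** Every weak solution lies in $W^{2,1}_{2,\rm loc}$. For concentric cylinders $Q_r\subset Q_{2r}\Subset\Omega$ and every matrix $A$,
$$\iint_{Q_r}H_v^2\le \frac C{r^2}\iint_{Q_{2r}}|Dv-A|^2. \tag{2.2}$$
Moreover, there is $p_0>2$ such that
$$\big((H_v^{p_0})_{Q_r}\big)^{1/p_0}\le C\big((H_v^2)_{Q_{2r}}\big)^{1/2}. \tag{2.3}$$

*Proof.* Subtracting an affine function from $F$, assume $F(A)=0$ and $DF(A)=0$. Write $a=DF$ and $b=D\psi$. Let $\phi=\eta^2$ with $\eta\in C_c^\infty(Q_{2r})$.

Convexity of the Legendre transform $\psi^*$ gives
$$\psi^*(b(v(t)))-\psi^*(b(v(t-h)))\le v(t)\cdot\big(b(v(t))-b(v(t-h))\big).$$
The last bracket equals $\operatorname{div}\int_{t-h}^ta(Dv)$. Multiply by $\phi/h$, integrate, and let $h\downarrow0$:
$$\iint-\phi_t\,\psi^*(b(v))+a(Dv)\cdot D(\phi v)\le0. \tag{2.4}$$

Let $t_1$ be the initial time of $Q_{2r}$, and put $v_h(t)=h^{-1}\int_{t_1}^te^{(s-t)/h}v(s)\,ds$. Then $h\,\partial_tv_h=v-v_h$, and $(v_h,Dv_h)\to(v,Dv)$ in $L^2(Q_{2r})$. From (2.4) subtract the two identities
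$$\iint-b(v)\cdot\partial_t(\phi v_h)+a(Dv)\cdot D(\phi v_h)=0,\qquad \iint\partial_t(\phi\,\psi(v_h))=0.$$
The result is
$$\iint\phi\,(b(v)-b(v_h))\cdot\partial_tv_h+a(Dv)\cdot D\big(\phi(v-v_h)\big)\le\iint\phi_tR_h,$$
where $R_h=\psi(v_h)-\psi(v)-b(v)\cdot(v_h-v)$ satisfies $0\le R_h\le\frac\Theta2|v-v_h|^2$.

By monotonicity,
$$(b(v)-b(v_h))\cdot\partial_tv_h\ge\theta h|\partial_tv_h|^2,\qquad a(Dv)\cdot(Dv-Dv_h)\ge h\,\partial_tF(Dv_h).$$
Dividing by $h$, we obtain
$$\theta\iint\eta^2|\partial_tv_h|^2\le\iint\phi_tF(Dv_h)+C\iint|\eta\,\partial_tv_h|\big(|D\eta||Dv-A|+|\eta_t||v-v_h|\big).$$
Apply Young's inequality and let $h\downarrow0$. This shows that $v_t\in L^2_{\rm loc}$ and
$$\iint_{Q_{3r/2}}|v_t|^2\le Cr^{-2}\iint_{Q_{2r}}|Dv-A|^2.$$

For almost every $t$ we now have $\operatorname{div}a(Dv)=D^2\psi(v)v_t\in L^2_{\rm loc}$. The standard elliptic difference quotient estimate gives
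$$\int_{B_r}|D^2v|^2\le C\int_{B_{3r/2}}\big(|v_t|^2+r^{-2}|Dv-A|^2\big).$$
Integration in time proves (2.2).

Together, (2.1) and (2.2) give $((H_v^2)_{Q_r})^{1/2}\le C((H_v^q)_{Q_{2r}})^{1/q}$ whenever $Q_{2r}\Subset\Omega$. Since $q<2$, Gehring's lemma for parabolic cylinders [GS] yields (2.3). ∎

**Lemma 2.2.** There is $p\in(2,\min(p_0,3))$ with the following property. Let $P$ be a constant symmetric matrix with $\theta\le P\le\Theta$, and let $G\in C^{1,1}$ satisfy $\lambda\le D^2G\le\Lambda$. If $w\in W_2^{2,1}(Q_1)$ solves
$$Pw_t=\operatorname{div}DG(Dw), \tag{2.5}$$
then
$$\operatorname*{ess\,sup}_{|t|<1/16}\int_{B_{1/4}}H_w^p\,dx\le C\|w\|^p_{W_2^{2,1}(Q_1)}.$$

*Proof.* Rescaling $w$ and $G$, assume that the norm is $1$. By (2.3) and a covering argument, $\|w_t\|_{L^{p_0}(Q_{3/4})}\le C$.

A time difference quotient $y$ of $w$ satisfies $Py_t=\operatorname{div}S$, where
$$S\cdot Dy\ge\lambda|Dy|^2,\qquad |S|\le\Lambda|Dy|. \tag{2.6}$$
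For $k>1$ put $\varrho=1+Py\cdot y$, $g(\varrho)=\min(\varrho,k)^{(p-2)/2}$ and $\mathcal G(\varrho)=\int_0^\varrho g$. Then
$$|y|\,|D(g(\varrho))|\le(p-2)\frac\Theta\theta\, g(\varrho)|Dy|.$$
Take $p$ with $(p-2)\Lambda\Theta/\theta\le\lambda/2$. Test with $\eta^2g(\varrho)y$, where $\eta\in C_c^\infty(Q_{1/2})$ equals $1$ on $Q_{1/3}$:
$$\frac12\frac d{dt}\int\eta^2\mathcal G+\frac\lambda2\int\eta^2g|Dy|^2\le\int|\eta\eta_t|\mathcal G+2\Lambda|\eta||D\eta|\,g\,|y||Dy|.$$
Young's inequality gives $\operatorname{ess\,sup}_t\int\eta^2\mathcal G\le C\iint_{Q_{1/2}}(1+|y|^p)\le C$. Let $k\to\infty$, and then let the step of the difference quotient tend to zero. We get $\int_{B_{1/3}}|w_t|^p\le C$ for almost every $|t|<1/9$.

At almost every such time, $y=\partial_jw$ satisfies $\operatorname{div}S=\partial_j(Pw_t)$, where $S=\partial_j[DG(Dw)]$ again obeys (2.6). For $p$ close enough to $2$, Meyers' estimate for elliptic systems [Gi, Ch. V] gives
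$$\|Dy\|_{L^p(B_{1/4})}\le C\big(\|y\|_{L^2(B_{1/3})}+\|w_t\|_{L^p(B_{1/3})}\big)\le C.\qquad∎$$

We fix this $p$ and put $\delta=p-2$.

## 3. Proof of Theorem A

Write $E=E_v$, $P(z)=D^2\psi(v(z))$ and $\mathfrak m(z,r)=((v)_{Q_r(z)},(Dv)_{Q_r(z)})$.

Consider cylinders $Q_{r_k}(z_k)\Subset\Omega$ with $E_k=E(z_k,r_k)>0$. Put $\pi_k(y,s)=z_k+(r_ky,r_k^2s)$ and $(c_k,A_k)=\mathfrak m(z_k,r_k)$, and define
$$v_k=\frac{v\circ\pi_k-c_k-r_kA_ky}{r_kE_k},\qquad F_k(M)=\frac{F(A_k+E_kM)-F(A_k)-E_kDF(A_k)\cdot M}{E_k^2}.$$
By (2.1), $\|v_k\|_{W^{2,1}_2(Q_1)}\le C$.

**Lemma 3.1.** Suppose that $P\circ\pi_k$ converges in $L^1(Q_1)$ to a constant matrix. Along a subsequence, $F_k\to G$ in $C^1_{\rm loc}$ and $v_k\rightharpoonup w$ in $W_2^{2,1}(Q_1)$, where $w$ solves (2.5) with that matrix. Whenever $Q_{2\tau}(\zeta)\Subset Q_1$,
$$\limsup_k\frac{E(\pi_k\zeta,\tau r_k)}{E_k}\le CE_w(\zeta,2\tau). \tag{3.1}$$

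*Proof.* The $F_k$ satisfy (1.1) and vanish to first order at $0$, so a subsequence converges in $C^1_{\rm loc}$. By compactness we may assume that $(v_k,Dv_k)\to(w,Dw)$ in $L^2$. The bounded coefficients $P\circ\pi_k$ converge in $L^2$. We can therefore pass to the limit in $(P\circ\pi_k)\partial_sv_k=\operatorname{div}DF_k(Dv_k)$.

By (2.2), the quotient in (3.1) is at most $C$ times the $L^2$ mean oscillation of $Dv_k$ on $Q_{2\tau}(\zeta)$. Pass to the limit and apply (2.1) to $w$. ∎

**Lemma 3.2.** Suppose that $E(z_0,r)=O(r^\kappa)$ as $r\to0$ for some $\kappa>0$. Then, for every $\alpha\in(0,1)$, $Dv$ is $\alpha$-Hölder continuous near $z_0$.

*Proof.* We claim that there is $\tau\in(0,1/4)$ such that, for each $R$ and some $\varepsilon=\varepsilon(R,\alpha,\psi,F)>0$, all cylinders $Q_r(z)\Subset\Omega$ satisfy
$$r\le\varepsilon,\quad E(z,r)\le\varepsilon,\quad|\mathfrak m(z,r)|\le R\quad\Longrightarrow\quad E(z,\tau r)\le\tau^\alpha E(z,r). \tag{3.2}$$

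If this fails for given $\tau$ and $R$, there are counterexamples with $r_k,E_k\to0$ and $(c_k,A_k)\to(c,A)$. Then $v\circ\pi_k\to c$ in $L^2$. So Lemma 3.1 applies, with the matrix $D^2\psi(c)$ and with $G(M)=\frac12D^2F(A)M\cdot M$. The limit system is linear and parabolic with constant coefficients, so $H_w\le C$ on $Q_{1/2}$. Now (3.1) gives $\tau^\alpha\le C\tau$, with $C$ independent of $R$. This is false for small $\tau$, which proves the claim.

By (2.1),
$$|\mathfrak m(z,r')-\mathfrak m(z,r)|\le C_\tau E(z,r)\qquad(\tau r\le r'\le r\le1). \tag{3.3}$$
The hypothesis thus gives an $R$ with $|\mathfrak m(z_0,r)|<R-1$ for all small $r$. Fix such an $r<\varepsilon$ with $E(z_0,r)<\min(\varepsilon,(1-\tau^\alpha)/C_\tau)$. These strict inequalities persist for $z$ near $z_0$.

Induction using (3.2) and (3.3) gives $|\mathfrak m(z,\tau^jr)|\le R$ and $E(z,\tau^jr)\le\tau^{j\alpha}E(z,r)$ for all $j$. We conclude by (2.1) and the parabolic Campanato criterion [DP]. ∎

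The estimate of Lemma 2.2 is not available for (1.2) itself. We transfer it one scale at a time.

Fix a time $t_0$. For a half-open cube $I\subset\mathbb R^n$ with centre $x_I$, put $r_I=4\operatorname{diam}I$, $Q_I=Q_{r_I}(x_I,t_0)$ and $E_I=E((x_I,t_0),r_I)$. For $x\in I$,
$$Q_{r_I/2}(x,t_0)\subset Q_I\subset Q_{2r_I}(x,t_0). \tag{3.4}$$

**Lemma 3.3.** For every $s>n-p$ there are an integer $N\ge20$ and $\varepsilon>0$ with the following property. Call $I$ *good* if $Q_I\Subset\Omega$ and $(|P-(P)_{Q_I}|)_{Q_I}\le\varepsilon$. If a good cube $I$ is divided into $N^n$ equal cubes $J$, then
$$\sum_JE_J^p\le N^sE_I^p.$$

*Proof.* Suppose that no $\varepsilon$ works for a given $N$. Take counterexamples $I_k$ with $\varepsilon=1/k$; necessarily $E_{I_k}>0$. Along a subsequence the means $(P)_{Q_{I_k}}$ converge, so Lemma 3.1 applies.

After rescaling, the cylinders $Q_J$ become fixed cylinders $Q_{1/N}(\zeta_J)$ with $\zeta_J\in B_{1/8}\times\{0\}$. Their doubles have bounded overlap and lie in $B_{1/4}\times(-4N^{-2},4N^{-2})$. By (3.1), Hölder's inequality and Lemma 2.2,
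$$N^s\le C\sum_JE_w(\zeta_J,2/N)^p\le CN^{n+2-p}\int_{-4N^{-2}}^{4N^{-2}}\int_{B_{1/4}}H_w^p\le CN^{n-p}.$$
This is false for large $N$. ∎

*Proof of Theorem A.* Part 1 follows from Lemma 2.1. If $z_0\notin\Sigma$, then (2.2) verifies the hypothesis of Lemma 3.2. This proves part 2.

*The parabolic dimension.* Define
$$Z_d=\Big\{z:\limsup_{r\to0}r^{-d}\iint_{Q_r(z)}H_v^p=\infty\Big\}.$$
This set is empty for $d\le0$. For $d>0$, Vitali's covering lemma gives $\mathcal P^d(Z_d)=0$. Outside $Z_d$,
$$E(z,r)=O\big(r^{1-(n+2-d)/p}\big). \tag{3.5}$$
By Lemma 3.2, $\Sigma\subset Z_d$ for every $d>n+2-p$. Hence $\dim_{\mathcal P}\Sigma\le n-\delta$.

*The time slices.* Let $z=(x,t_0)\notin Z_{n-p}$. Then $E(z,r)=O(r^{-2/p})$ by (3.5). Summing (3.3) over dyadic scales gives $(Dv)_{Q_r(z)}=O(r^{-2/p})$. By (2.1), the mean oscillation of $v$ on $Q_r(z)$ is $O(r^{1-2/p})$. Thus the means of $v$ converge to some $c$, and $(|v-c|)_{Q_r(z)}\to0$.

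Fix $s>n-p$ and $\kappa>0$, and take $N,\varepsilon$ from Lemma 3.3. Since $D^2\psi$ is bounded and continuous, (3.4) shows that every sufficiently small cube containing $x$ is good.

For a good $N$-adic cube $I_0$, let $\mathcal T_0=\{I_0\}$, and let $\mathcal T_{k+1}$ consist of the children of the good cubes in $\mathcal T_k$. Lemma 3.3 gives $\sum_{I\in\mathcal T_k}E_I^p\le N^{sk}E_{I_0}^p$. Therefore
$$\#\{I\in\mathcal T_k:E_I>N^{-\kappa k}\}\le N^{(s+p\kappa)k}E_{I_0}^p.$$
Let $Y(I_0)$ be the set of points that lie in such a cube for infinitely many $k$. It is empty if $s+p\kappa<0$. Otherwise it has dimension at most $s+p\kappa$.

Choose $I_0\ni x$ so that all its $N$-adic subcubes containing $x$, including $I_0$ itself, are good. If $x\notin Y(I_0)$, then $E(z,r)=O(r^\kappa)$ by (3.4), so $z\notin\Sigma$. Consequently
$$\Sigma_{t_0}\subset\{x:(x,t_0)\in Z_{n-p}\}\cup\bigcup_{I_0}Y(I_0),$$
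and the union is countable.

If $n\le2$, choose $s,\kappa$ with $s+p\kappa<0$. All the sets on the right are then empty. If $n\ge3$, let $s\downarrow n-p$ and $\kappa\downarrow0$ to get $\dim_{\mathcal H}\Sigma_{t_0}\le n-p=n-2-\delta$. ∎

## 4. Proof of Theorem B

We work in $\mathbb R^3$ until the last paragraph. We construct $u$ together with a divergence-free matrix field $\sigma$, and then find $F$ with $DF(Du)=\sigma$.

### 4.1. States and fields

A *state* with $m$ rows is a pair $X=(M,\sigma)$ of $m\times3$ matrices. For two states define
$$\beta(X,X')=\tfrac12\sigma\cdot M+\tfrac12\sigma'\cdot M'-\sigma\cdot M'.$$
With $f=\frac12\sigma\cdot M$ and $f'=\frac12\sigma'\cdot M'$, this is the Taylor remainder $f'-f-\sigma\cdot(M'-M)$. Also,
$$\beta(X,X')+\beta(X',X)=(\sigma-\sigma')\cdot(M-M'). \tag{4.1}$$

We write $\oplus$ for the stacking of rows; $\beta$ is additive under this operation. For a vector $e=(e^1,\dots,e^k)$ let $X\otimes e=e^1X\oplus\dots\oplus e^kX$. If $e,e'$ are unit vectors and $a=e\cdot e'=1-\frac12|e-e'|^2$, then
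$$\begin{aligned}\beta(X\otimes e,X'\otimes e')&=a\,\beta(X,X')+(1-a)\big(\beta(X,0)+\beta(0,X')\big),\\ |X\otimes e-X'\otimes e'|^2&=a\,|X-X'|^2+(1-a)\big(|X|^2+|X'|^2\big).\end{aligned} \tag{4.2}$$

A *field* is a state-valued map $\Phi=(M,\sigma)\in L^2_{\rm loc}$ such that, in distributions, the rows of $M$ are curl free and the rows of $\sigma$ are divergence free. On a ball, $M=Du$ for some $u$. Where $\Phi$ is smooth, define the vector $\omega(\Phi)$ by
$$\omega_k(\Phi)=\sigma\cdot\partial_kM-M\cdot\partial_k\sigma .$$
This too is additive under $\oplus$. Call $\Phi$ *balanced* if $\omega(\Phi)=0$.

The function $y\mapsto\beta(\Phi(x),\Phi(y))$ vanishes at $y=x$ and has gradient $-\omega/2$ there. Hence a smooth balanced field on a ball satisfies
$$|\beta(\Phi(x),\Phi(y))|\le C\|\Phi\|_{C^2}^2|x-y|^2. \tag{4.3}$$

### 4.2. Homogeneous fields with almost critical growth

Write $\hat x=x/|x|$ and $\iota_\gamma(x)=|x|^{-\gamma}\hat x$. The symbol $\simeq$ means that each side is bounded by a constant multiple of the other.

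**Lemma 4.1.** For every $\gamma\in(0,\frac12)$ there is a field $\Phi_\gamma$ on $\mathbb R^3$, homogeneous of degree $-\gamma$, smooth and balanced away from $0$, such that
$$\beta(\Phi_\gamma(x),\Phi_\gamma(y))\simeq|\Phi_\gamma(x)-\Phi_\gamma(y)|^2\simeq|\iota_\gamma(x)-\iota_\gamma(y)|^2. \tag{4.4}$$

*Proof.* Let $q$ be a polynomial with $q(\pm1)=0$, and choose a polynomial $h$ with $(1-t^2)h'=q$. Write $h(\hat x\cdot\hat y)=\sum_iZ_i(\hat x)Y_i(\hat y)$ as a finite sum with polynomials $Z_i,Y_i$. Using the gradient and Laplacian of the unit sphere, define the rows of $\Phi_\gamma=(Du,\sigma)$ by
$$u_i=|x|^{1-\gamma}Y_i(\hat x),\qquad\sigma_i=|x|^{-\gamma}\big(-(\Delta_SZ_i)\hat x+(2-\gamma)\nabla_SZ_i\big).$$
Then $\operatorname{div}\sigma_i=0$. This also holds across the origin, because $\gamma<2$.

With $t=\hat x\cdot\hat y$,
$$\sum_i\sigma_i(x)u_i(y)=|x|^{-\gamma}|y|^{1-\gamma}\big(-q'(t)\hat x+(2-\gamma)h'(t)(\hat y-t\hat x)\big).$$
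Take the divergence in $y$, using
$$\operatorname{div}_y\big(|y|^{1-\gamma}\phi(t)\hat x\big)=|y|^{-\gamma}\big((1-\gamma)t\phi+(1-t^2)\phi'\big),\qquad\operatorname{div}_y\big(|y|^{1-\gamma}\phi(t)\hat y\big)=(3-\gamma)|y|^{-\gamma}\phi.$$
We find that $\sigma(x)\cdot Du(y)=|x|^{-\gamma}|y|^{-\gamma}g(t)$, where
$$g=\mathcal Lq:=-(1-t^2)q''-(3-2\gamma)tq'+(2-\gamma)^2q.$$

We now choose $q$. Since
$$\mathcal Lt^j=(j-2+\gamma)^2t^j-j(j-1)t^{j-2},$$
the operator $\mathcal L$ is invertible on odd polynomials. For odd $j$ put $\mu_j=(\mathcal L^{-1}t^j)(1)$. Then
$$\mu_1=(1-\gamma)^{-2},\qquad(j-2+\gamma)^2\mu_j=1+j(j-1)\mu_{j-2}.$$
Thus $\mu_j>0$, and
$$\frac{\mu_j/j}{\mu_{j-2}/(j-2)}\ge\frac{(j-1)(j-2)}{(j-2+\gamma)^2}=1+\frac{1-2\gamma}j+O(j^{-2}).$$
Because $\gamma<\frac12$, it follows that $\mu_j/j\to\infty$.

Choose an odd $j$ with $\kappa:=\mu_1/\mu_j<1/j$. Put $g=t-\kappa t^j$ and $q=\mathcal L^{-1}g$. Then $q(\pm1)=0$ and $g(1)>0$, and $g'\ge1-j\kappa>0$ on $[-1,1]$. With $a=|x|^{-\gamma}$ and $b=|y|^{-\gamma}$ we obtain
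$$\beta(\Phi_\gamma(x),\Phi_\gamma(y))=\tfrac12g(1)(a-b)^2+ab\,(g(1)-g(t))\simeq(a-b)^2+2ab(1-t).$$
The last expression equals $|\iota_\gamma(x)-\iota_\gamma(y)|^2$.

The lower bound for $|\Phi_\gamma(x)-\Phi_\gamma(y)|$ now follows from (4.1). The upper bound holds because $\Phi_\gamma\circ\iota_\gamma^{-1}$ is one-homogeneous and smooth away from $0$, hence Lipschitz. Finally, $y=x$ minimizes $\beta(\Phi_\gamma(x),\Phi_\gamma(y))$, so $\omega=0$. ∎

### 4.3. Cutting off a balanced field

Let $\mathcal A=\{\frac12<|x|<1\}$.

**Lemma 4.2.** Let $\Phi$ be either a smooth balanced field on $\overline B_2$, or a direct sum of fields from Lemma 4.1. Append eleven zero rows to $\Phi$. There are fields $\Phi^{\rm in}$ and $\Phi^{\rm out}$, smooth and balanced on $B_2\setminus\{0\}$, such that

- $\Phi^{\rm in}=\Phi$ on $B_{1/2}$ and $\Phi^{\rm in}=0$ outside $B_1$;
- $\Phi^{\rm out}=0$ on $B_{1/2}$ and $\Phi^{\rm out}=\Phi$ outside $B_1$.

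If $\Phi$ ranges over a bounded subset of $C^\infty(\overline B_2)$, then so do these fields.

*Proof.* Write $\Phi=(Du,\sigma)$ with $u(0)=0$. Row by row, $\sigma=\operatorname{curl}V$, where $V(x)=\int_0^1t\,\sigma(tx)\times x\,dt$.

Fix an annulus $\mathcal A'\Subset\mathcal A$. Fix a smooth radial function $\chi$, with $D\chi$ supported in $\mathcal A'$, that equals $1$ on the side to be kept and $0$ on the other side. Put
$$\tilde\Phi=(D(\chi u),\operatorname{curl}(\chi V)).$$
Then $\tilde\omega=\omega(\tilde\Phi)$ belongs to $C_c^\infty(\mathcal A')$. We will cancel it using the eleven extra rows.

*Moments of $\tilde\omega$.* Every smooth field $(Du,\sigma)$ satisfies
$$\omega_k=\operatorname{div}\big(2\sigma^T\partial_ku-(\sigma\cdot Du)\mathbf e_k\big),\qquad x\cdot\omega=\operatorname{div}\big(\sigma^T(2Du\,x+u)-(\sigma\cdot Du)x\big),$$
where the $\mathbf e_k$ are the coordinate vectors. For the balanced field $\Phi$, the fluxes of these vector fields through $\partial B_R$ do not depend on $R$. They tend to zero as $R\to0$, so they vanish. Applying the divergence theorem to $\tilde\Phi$ on $\mathcal A$ gives
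$$\int\tilde\omega=0,\qquad\int x\cdot\tilde\omega=0.$$

We use Bogovskiĭ's operator on $\mathcal A'$ [Ga, §III.3]. It is a linear right inverse of the divergence, it maps mean-zero $C_c^\infty$ functions to $C_c^\infty$ vector fields, and it is bounded from $H^k_0$ to $H_0^{k+1}$ for all $k$. It gives a $3\times3$ matrix field $Z\in C_c^\infty(\mathcal A')$ with $\operatorname{div}Z=-\tilde\omega$ row by row. Moreover, $\int\operatorname{tr}Z=\int x\cdot\tilde\omega=0$.

*The first eight rows.* Products of a symmetric and an antisymmetric matrix span the trace-free matrices. Indeed, for matrix units with $k\ne l$,
$$E_{kk}(E_{kl}-E_{lk})=E_{kl},\qquad(E_{kl}+E_{lk})(E_{lk}-E_{kl})=E_{kk}-E_{ll}.$$
Hence $Z=\frac13(\operatorname{tr}Z)I+2\sum_{i=1}^8S_iW_i$, where the $S_i$ are fixed symmetric matrices and the $W_i(x)$ are antisymmetric and linear in $Z(x)$.

Fix $\zeta\in C_c^\infty(\mathcal A)$ equal to $1$ on $\mathcal A'$, and add the rows
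$$u_i=\tfrac12\zeta\,S_ix\cdot x,\qquad\sigma_i=\operatorname{div}W_i.$$
Antisymmetry gives $\operatorname{div}\sigma_i=0$. The $i$th row contributes $2\operatorname{div}(S_iW_i)-\nabla(\sigma_i\cdot Du_i)$ to $\omega$. The total $\omega$ is therefore $\nabla\phi$, where
$$\phi=-\tfrac13\operatorname{tr}Z-\sum_i\sigma_i\cdot Du_i\in C_c^\infty(\mathcal A'),\qquad\int\phi=0.$$

*The last three rows.* Use the same operator to write $\phi=\operatorname{div}Y$ with $Y\in C_c^\infty(\mathcal A')$. For $k=1,2,3$ add the row
$$u_k'=\zeta x_k,\qquad\sigma_k'=\tfrac12\big((\operatorname{div}Y)\mathbf e_k-\partial_kY\big).$$
Each $\sigma'_k$ is divergence free. Together these rows contribute $-\nabla\sum_k\sigma'_k\cdot\mathbf e_k=-\nabla\phi$, so the resulting field is balanced.

Every operation used preserves bounded subsets of $C^\infty$. ∎

### 4.4. A self-similar field

We insert many small copies of a homogeneous field into a region where that field is smooth. Each copy is switched on where the variation of its parent dominates. The parent is then switched off where the copy dominates. At most two generations are present at any point, so two blocks of coordinates suffice. Using two homogeneities lets us recover the generation from the value of the field.

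**Parameters.** Fix $\varepsilon\in(0,\frac1{10})$, and put $\gamma=\frac12-\varepsilon$ and $\gamma'=\gamma-\varepsilon$. Let $\Phi_*$ be $\Phi_\gamma\oplus\Phi_{\gamma'}$ with eleven zero rows appended. For small $r>0$ put
$$L=r^{-2\varepsilon},\qquad\rho=r^{1+\gamma-3\varepsilon}=r^{3/2-4\varepsilon}.$$
In this subsection, *constants may depend on $\varepsilon$ but not on $r$*, and $r$ is taken sufficiently small.

**The singular set.** Choose a maximal $5\rho$-separated set $z_1,\dots,z_N$ in $\{r/8\le|x|\le r/4\}$. Then $N\simeq(r/\rho)^3$. Put $T_i(x)=z_i+\rho x$. The balls $T_i(\overline B_2)$ are disjoint and lie in $\{r/10<|x|<r/3\}$.

For a word $w=i_1\dots i_k$ of length $|w|=k\ge0$, let $T_w=T_{i_1}\circ\dots\circ T_{i_k}$. Let $K_0$ be the attractor of the maps $T_i$, and let $K=K_0\cup\{T_w(0):w\text{ a word}\}$. The set $K$ is compact. By the dimension formula for separated self-similar sets [Hu],
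$$\dim_{\mathcal H}K=\frac{\log N}{\log(1/\rho)}\longrightarrow\frac{3-24\varepsilon}{3-8\varepsilon}\qquad(r\to0). \tag{4.5}$$

**Labels.** Define $a_w\in\mathbb R^N$ by $a_\emptyset=0$ and $a_{wi}=\frac14a_w+\mathbf e_i$. Let
$$e_w=\frac{(1,a_w)}{|(1,a_w)|}\in\mathbb R^{N+1}.$$
Since $|a_w|\le\frac43$, we have $|e_w-e_{w'}|\simeq|a_w-a_{w'}|$ with absolute constants. Consequently
$$e_w\cdot e_{w'}\ge0,\qquad|e_{wi}-e_{w'i}|\simeq|e_w-e_{w'}|,\qquad|e_{wi}-e_{w'j}|\ge c\quad(i\ne j). \tag{4.6}$$
Distinct words have distinct labels, as one sees by removing last letters successively.

**The building block.** Let $\Psi_0=\Phi_*^{\rm in}$, extended by zero. The balanced fields
$$\eta\mapsto r^\gamma\Phi_*(T_i(r\eta))$$
are bounded in $C^\infty(\overline B_2)$, uniformly in $i$ and $r$. Let $\Psi_i$ be their "out" cutoffs from Lemma 4.2. In both cases we use the eleven zero rows already present. Define the field
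$$\Xi(x)=\begin{cases}r^{-\gamma}\Psi_i(\eta)&\text{if }x=T_i(r\eta),\ |\eta|<1,\ 1\le i\le N,\\ \Psi_0(x)&\text{otherwise.}\end{cases}$$
It is smooth away from $0$. It vanishes outside $B_1$ and on each $T_i(B_{r/2})$.

**The field.** Put
$$\Xi_w=L^{|w|}(\Xi\circ T_w^{-1})\otimes e_w,\qquad\Phi=\Big(\sum_{|w|\text{ even}}\Xi_w\Big)\oplus\Big(\sum_{|w|\text{ odd}}\Xi_w\Big).$$
We call the two summands the *halves* of $\Phi$.

The sum over $|w|=k$ has squared $L^2$ norm $(L^2N\rho^3)^k\|\Xi\|_{L^2}^2$, and $L^2N\rho^3\le Cr^{3-4\varepsilon}<1$. Thus $\Phi$ is a field in $L^2$. Away from $K$ the sums are locally finite and $\Phi$ is smooth.

We will use the following separation property:
$$\text{on }T_w\Big(B_2\setminus\bigcup_iT_i(B_{r/3})\Big),\text{ the half of parity }|w|\text{ equals }\Xi_w. \tag{4.7}$$
Indeed, if neither of $w,w'$ extends the other, then $T_w(B_2)$ and $T_{w'}(B_2)$ are disjoint. If $w'$ extends $wij$, then $T_{w'}(B_2)\subset T_{wi}(B_{r/3})$, where $\Xi_w$ vanishes. The same holds with $w$ and $w'$ exchanged.

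**Proposition 4.3.** For small $r$, the map $\Phi$ is an injective immersion on $B_{1/2}\setminus K$, and $|\Phi(x)|\to\infty$ as $x$ approaches $K$. Moreover,
$$\beta(\Phi(x),\Phi(y))\ge c\,|\Phi(x)-\Phi(y)|^2\qquad(x,y\in B_{1/2}\setminus K). \tag{4.8}$$

*Proof.* Call a half of $\Phi(x)$ *pure* if it equals $L^{|w|}\Phi_*(\xi)\otimes e_w$ with $x=T_w\xi$.

**Step 1: immersion and blow-up.** Given $x\in B_{1/2}\setminus K$, let $w$ be the longest word with $x\in T_w(B_{1/2})$, and put $\xi=T_w^{-1}x$. Then $\Xi=\Phi_*$ near $\xi$. By (4.7), one half of $\Phi$ is pure near $x$. By (4.4), $\Phi$ is an immersion at $x$, and $|\Phi(x)|\ge cL^{|w|}|\xi|^{-\gamma}$.

If $x$ approaches $K_0$, then $|w|\to\infty$. If $x$ approaches $T_{w_0}(0)$, then eventually $w=w_0$, and $\xi\to0$. In both cases $|\Phi(x)|\to\infty$.

**Step 2: a coarse estimate.** A positive multiple of a value of $\Phi_\nu$ is again a value of $\Phi_\nu$. Letting $|y|\to\infty$ in (4.4) also allows comparison with the zero state. So (4.2), (4.4) and (4.6) show that two pure halves
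$$X=L^k\Phi_*(\xi)\otimes e_w,\qquad X'=L^{k'}\Phi_*(\xi')\otimes e_{w'}$$
satisfy
$$\beta(X,X')\ge c|X-X'|^2,\qquad\beta(X,0)=\beta(0,X)\ge c|X|^2, \tag{4.9}$$
$$\sum_{\nu\in\{\gamma,\gamma'\}}\big|L^k\iota_\nu(\xi)-L^{k'}\iota_\nu(\xi')\big|+L^k|\xi|^{-\gamma}|e_w-e_{w'}|\le C|X-X'|. \tag{4.10}$$

Inside $B_{1/2}$, the cutoffs act only on the pairwise disjoint shells $T_{wi}(\mathcal A)$ and $T_{wi}(r\mathcal A)$. Define
$$d(x)=\begin{cases}L^{|w|+1}&x\in T_{wi}(\mathcal A),\\ L^{|w|}r^{-\gamma}&x\in T_{wi}(r\mathcal A),\\0&\text{elsewhere.}\end{cases}$$
Each half of $\Phi(x)$ is pure or has norm at most $Cd(x)$.

Fix $x,y$, and put $\Delta=|\Phi(x)-\Phi(y)|$ and $d=\max(d(x),d(y))$. All estimates below hold for both orders of the arguments of $\beta$, so we may assume $d=d(x)$.

If $X$ is pure and $|Y|\le Cd$, then
$$\beta(X,Y)\ge c|X|^2-C|X||Y|-C|Y|^2\ge c'|X-Y|^2-Cd^2.$$
The final bound also holds if both states have norm at most $Cd$. By (4.9), it holds if both are pure. Adding the two halves gives
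$$\beta(\Phi(x),\Phi(y))\ge c\Delta^2-Cd^2.$$
This proves (4.8) when $\Delta\ge C_1d$, for a suitable constant $C_1$.

Suppose $\Delta=d=0$. The pure half at $x$ from Step 1 is nonzero, so the same half at $y$ is pure. By (4.10), their labels agree, hence so do their words and their points $\xi$. Thus $x=y$.

It remains to prove (4.8) and injectivity when
$$d=d(x)>0,\qquad\Delta\le C_1d.$$

**Step 3: locating $y$.** There are a word $w$, a letter $i$ and $\eta\in\mathcal A$ for which one of the following holds.

- (a) $x=T_{wi}\eta$ and $d=L^{|w|+1}$. Put $\bar w=w$ and $\xi=T_i\eta$.
- (b) $x=T_{wi}(r\eta)$ and $d=L^{|w|}r^{-\gamma}$. Put $\bar w=wi$ and $\xi=r\eta$.

Let $k=|\bar w|$. In both cases one half of $\Phi(x)$ is $X=L^k\Phi_*(\xi)\otimes e_{\bar w}$, with $r/10\le|\xi|\le r$. The choice of parameters gives
$$L^k|\xi|^{-\gamma}\ge L^k|\xi|^{-\gamma'}\ge L^kr^{-\gamma'}\ge r^{-\varepsilon}d. \tag{4.11}$$
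In case (a) the last inequality uses $\gamma'\ge3\varepsilon$. In case (b) it is an equality.

The same half $X'$ of $\Phi(y)$ has norm at least $(cr^{-\varepsilon}-C_1)d$. For small $r$ it must therefore be pure, say $X'=L^{k'}\Phi_*(\xi')\otimes e_{\bar w'}$ with $y=T_{\bar w'}\xi'$ and $k'=|\bar w'|$. By (4.10) and (4.11),
$$L^{k'-k}\big(|\xi|/|\xi'|\big)^\nu=1+O(r^\varepsilon)\qquad\text{for }\nu=\gamma\text{ and }\nu=\gamma'.$$
Dividing these two relations gives $|\xi'|/|\xi|=1+O(r^\varepsilon)$. Then $L^{k'-k}=1+O(r^\varepsilon)$, which forces $k'=k$.

The map $\iota_\gamma$ is bi-Lipschitz on $\{1/20\le|x|\le2\}$. After scaling, (4.10) therefore yields
$$\frac{|\xi-\xi'|}r+|e_{\bar w}-e_{\bar w'}|\le CL^{-k}r^\gamma\Delta. \tag{4.12}$$
In particular, $\Delta=0$ implies $x=y$. This completes the proof of injectivity.

**Step 4: the other half.** Let $Y,Y'$ be the remaining halves of $\Phi(x),\Phi(y)$. We claim that
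$$Y=d\,\Psi_j(\eta)\otimes e,\qquad Y'=d\,\Psi_j(\eta')\otimes e'$$
for some $j\in\{0,\dots,N\}$, some point $\eta'$ and labels $e,e'$ with
$$|\eta-\eta'|+|e-e'|\le Cr^\varepsilon\Delta/d. \tag{4.13}$$
Note that (4.13) implies $|\eta-\eta'|<1/8$ for small $r$, and hence $3/8<|\eta'|<9/8$.

In case (a), write $\bar w'=w'$ and $\xi'=T_i\eta'$. Take $e=e_{wi}$ and $e'=e_{w'i}$. Since $L^{-k}=L/d$ and $Lr^{1+\gamma}/\rho=r^\varepsilon$, (4.12) and (4.6) give (4.13). By (4.7), applied to $wi$ and $w'i$, the halves have the stated form with $j=0$.

In case (b), the right side of (4.12) equals $Cr^{2\varepsilon}\Delta/d$. By (4.6), $\bar w'$ has the same last letter as $\bar w$, so $\bar w'=w'i$. Write $\xi'=r\eta'$, and take $e=e_w$ and $e'=e_{w'}$. Again (4.12) and (4.6) give (4.13). By (4.7), applied to $w$ and $w'$, the halves have the stated form with $j=i$. This proves the claim.

The fields $\Psi_j$ are balanced and uniformly bounded in $C^2(B_{1/8}(\eta))$. So (4.2), (4.3) and (4.13) give
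$$|\beta(Y,Y')|+|Y-Y'|^2\le Cd^2\big(|\eta-\eta'|^2+|e-e'|^2\big)\le Cr^{2\varepsilon}\Delta^2.$$
Hence $|X-X'|^2\ge\Delta^2/2$ for small $r$. By (4.9),
$$\beta(\Phi(x),\Phi(y))\ge(c/2-Cr^{2\varepsilon})\Delta^2.$$
This proves (4.8) for small $r$. ∎

### 4.5. The integrand

We use the following extension theorem [ALM, Theorem 2.4]. Suppose $f:S\to\mathbb R$ and $G:S\to\mathbb R^l$, on an arbitrary set $S\subset\mathbb R^l$, satisfy
$$f(M')-f(M)-G(M)\cdot(M'-M)\ge c\,|G(M')-G(M)|^2\qquad(M,M'\in S)$$
for some $c>0$. Then there is a convex function on $\mathbb R^l$ with globally Lipschitz gradient whose value and gradient on $S$ are $f$ and $G$.

**Lemma 4.4.** Let $\Gamma'\subset\mathbb R^l$ be a smooth embedded submanifold, and let $\Gamma\subset\Gamma'$ be closed in $\mathbb R^l$. Suppose that $f,G$ are smooth on $\Gamma'$ and satisfy there
$$f(M')-f(M)-G(M)\cdot(M'-M)\ge c\big(|M'-M|^2+|G(M')-G(M)|^2\big). \tag{4.14}$$
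Then there is $F\in C^\infty(\mathbb R^l)$ with $0<\lambda\le D^2F\le\Lambda$ and $DF=G$ on $\Gamma$.

*Proof.* Apply the quoted theorem to $(f-\frac c2|M|^2,\,G-cM)$, and add $\frac c2|M|^2$ to the result. This gives an extension $F_0\in C^{1,1}$ of $(f,G)$ with $c\le D^2F_0\le C$ almost everywhere.

*A smooth extension near $\Gamma'$.* On a tubular neighbourhood of $\Gamma'$, let $\pi$ be the normal projection and put $\varrho=|M-\pi M|$. Define
$$\tilde F(M)=f(\pi M)+G(\pi M)\cdot(M-\pi M)+A\varrho^2.$$
On $\Gamma'$ we have $\tilde F=f$ and $D\tilde F=G$. For tangent vectors $\tau$ and normal vectors $\nu$, (4.14) and the definition give
$$D^2\tilde F\,\tau\cdot\tau\ge2c|\tau|^2,\qquad|D^2\tilde F\,\tau|\le C|\tau|,\qquad D^2\tilde F\,\nu\cdot\nu=2A|\nu|^2,$$
with $C$ independent of $A$. Fix $A$ large. There are then constants $0<\lambda_0<\Lambda_0$ and an open set $U\supset\Gamma'$ with $\lambda_0\le D^2\tilde F\le\Lambda_0$ on $U$. We may assume that $F_0$, and hence its mollifications $F_0^h$, satisfy the same bounds.

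*Local gluing.* Choose a locally finite smooth partition of unity $(\zeta_j)_{j\ge1}$ with compact supports, each contained in $U$ or disjoint from $\Gamma$. We claim that near $\operatorname{supp}\zeta_j$ there is a smooth function $F_j$ such that

- $\lambda_0/2\le D^2F_j\le2\Lambda_0$;
- $(F_j,DF_j)=(f,G)$ at points of $\Gamma$;
- $F_j$ is as close to $F_0$ in $C^1$ as we wish.

If the support misses $\Gamma$, take $F_j=F_0^h$. Otherwise take
$$F_j=\chi\tilde F+(1-\chi)F_0^h,\qquad\chi=\chi_0\Big(\frac{\log\varrho}{\log a}\Big).$$
Here $a>0$ is small, and $\chi_0:\mathbb R\to[0,1]$ is smooth, zero on $(-\infty,1]$ and one on $[2,\infty)$. We set $\chi=1$ where $\varrho=0$.

Near $\operatorname{supp}\zeta_j$,
$$|\tilde F-F_0|\le C_j\varrho^2,\qquad|D\tilde F-DF_0|\le C_j\varrho,\qquad\varrho|D\chi|+\varrho^2|D^2\chi|\le C_j/|\log a|.$$
So $D^2F_j$ differs from $\chi D^2\tilde F+(1-\chi)D^2F_0^h$ by at most $C_j/|\log a|+o(1)$ as $h\to0$. Choosing first $a$ and then $h$ small proves the claim.

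*Global gluing.* Put $F=\sum_j\zeta_jF_j$. Then $DF=G$ on $\Gamma$. Since $\sum_j\zeta_j=1$,
$$\Big|D^2F-\sum_j\zeta_jD^2F_j\Big|\le\sum_j\big(2|D\zeta_j||DF_j-DF_0|+|D^2\zeta_j||F_j-F_0|\big).$$
Choose $F_j$ so that the $j$th term is at most $2^{-j}\lambda_0/4$. Then $\lambda_0/4\le D^2F\le3\Lambda_0$. ∎

### 4.6. Conclusion

By (4.5), we can choose $\varepsilon$ and then $r$ so that Proposition 4.3 holds and $\dim_{\mathcal H}K>s-(n-3)$. Write $\Phi=(Du,\sigma)$ on $B_{1/2}$, with $u\in H^1$. The set $K$ is a null set contained in $B_{1/4}$.

By (4.1) and (4.8),
$$|\Phi(x)-\Phi(y)|\le C|Du(x)-Du(y)|.$$
Therefore $Du$ is itself an injective immersion on $B_{1/2}\setminus K$, and $|Du|\to\infty$ at $K$. Its restriction to $\overline B_{1/3}\setminus K$ is proper. It follows that $\Gamma'=Du(B_{1/3}\setminus K)$ is an embedded submanifold and that $\Gamma=Du(\overline B_{1/4}\setminus K)$ is closed.

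On $\Gamma'$ define
$$G(Du(x))=\sigma(x),\qquad f(Du(x))=\tfrac12\sigma(x)\cdot Du(x).$$
Then (4.8) is exactly (4.14). Lemma 4.4 provides $F$ with $DF(Du)=\sigma$ almost everywhere in $B_{1/4}$. Since $\Phi$ is a field, $\operatorname{div}DF(Du)=0$ there. Replacing $u$ by $4u(\cdot/4)$ proves Theorem B for $n=3$.

For $n>3$, extend $u$ to be independent of the additional variables, and use the integrand $F(M')+\frac12|M''|^2$, where $M'$ consists of the first three columns and $M''$ of the rest. The singular set is $(4K\times\mathbb R^{n-3})\cap B_1$, which has dimension $\dim_{\mathcal H}K+n-3>s$. ∎
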